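\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\til}{\widetilde}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title{Boundary and lens rigidity for $C^2$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Michel's boundary rigidity conjecture for simple surfaces whose metric is only of class $C^2$. In the same regularity, and with no convexity assumption on the boundary, we show that a non-trapping surface without conjugate points is determined by its lens data, that its conformal class is determined by its scattering map, and that its boundary distance determines it if it is simply connected. The proof pairs an invariant function of one metric with an invariant function of the other, and requires neither the normal operator nor boundary determination.
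\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian surface with non-empty smooth boundary. We ask whether $g$ can be recovered from measurements at $\pl M$ when it is only of class $C^2$. This is the regularity at which the hypotheses of the problem acquire their classical meaning: the curvature is continuous, and the geodesic flow $\varphi_t$ on the unit tangent bundle $SM$ is $C^1$. The measurements are the \emph{boundary distance function} $\beta_g:=d_g|_{\pl M\times\pl M}$, the \emph{exit time} and the \emph{scattering map}
\[
\tau_g(y):=\sup\{t\geq0\ |\ \varphi_{[0,t]}(y)\subset SM\},\qquad \sigma_g(y):=\varphi_{\tau_g(y)}(y),\qquad y\in\pl SM .
\]
The pair $(\tau_g,\sigma_g)$ is called the \emph{lens data}. The surface is \emph{non-trapping} if it contains no geodesic ray, and it has \emph{no conjugate points} if no geodesic segment contained in $M$ has conjugate endpoints. It is \emph{simple} if it is a disk with these two properties and with strictly convex boundary.

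Michel \cite{Mi} conjectured that simple manifolds are determined by their boundary distance, and Pestov and Uhlmann \cite{PU} proved this for $C^\infty$ surfaces. Our first theorem shows that two derivatives are enough.

\begin{thm}\label{th1}
Let $(M_1,g_1)$ be a simple $C^2$ surface, and let $(M_2,g_2)$ be any compact connected $C^2$ surface with $\pl M_2=\pl M_1$ and $\beta_{g_2}=\beta_{g_1}$. Then there is a $C^1$ diffeomorphism $\psi:M_1\to M_2$ such that $\psi|_{\pl M_1}={\rm Id}$ and $\psi^*g_2=g_1$.
\end{thm}

Convexity can be dropped when both metrics satisfy the remaining hypotheses.

\begin{thm}\label{th2}
Let $g_1,g_2$ be non-trapping $C^2$ metrics without conjugate points on a compact disk $M$. If $\beta_{g_1}=\beta_{g_2}$, then $\psi^*g_2=g_1$ for some $C^1$ diffeomorphism $\psi$ of $M$ fixing $\pl M$ pointwise.
\end{thm}

To compare the lens data of two surfaces, we fix an isometry between their boundaries and use it to write $\pl M_1=\pl M_2$. We identify $\pl SM_1$ with $\pl SM_2$ by matching the tangential components and the inward normal components. The next two theorems allow any topology.

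\begin{thm}\label{th3}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be oriented non-trapping $C^2$ surfaces without conjugate points, with the same oriented boundary. If $\sigma_{g_1}=\sigma_{g_2}$ almost everywhere, then there is a $C^1$ diffeomorphism $\psi:M_1\to M_2$ such that $\psi|_{\pl M_1}={\rm Id}$ and $\psi^*g_2=e^{2\rho}g_1$, where $\rho\in C^0(M_1)$ vanishes on $\pl M_1$.
\end{thm}

\begin{thm}\label{th4}
Two non-trapping $C^2$ surfaces without conjugate points, orientable or not, that have the same lens data are isometric by a $C^1$ diffeomorphism which is the identity on the boundary.
\end{thm}

All four theorems rest on a linear statement. On an oriented surface, a function on $SM$ has a Fourier series in the circle fibers. We say that it \emph{has modes $\geq k$} if its coefficients of index less than $k$ vanish. Let $X$ be the geodesic vector field.

\begin{thm}\label{th5}
Let $(M,g)$ be an oriented non-trapping $C^2$ surface without conjugate points. For every $F\in H^1(SM)$ with modes $\geq1$, there is $w\in H^1(SM)$ with modes $\geq2$ such that $Xw=F$.
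\end{thm}

Let us compare these results with earlier ones. For smooth metrics, boundary rigidity within a conformal class is due to Mukhometov \cite{Mu}, and the negatively curved case to Croke \cite{Cr90} and Otal \cite{Ot}. After \cite{PU}, Guillarmou \cite{Gu} recovered the conformal class in the presence of a hyperbolic trapped set, and Guillarmou, Mazzucchelli and Tzou \cite{GMT} removed the convexity of the boundary. Theorems \ref{th2}, \ref{th3} and \ref{th4} are the $C^2$ counterparts of the three rigidity theorems of \cite{GMT}. There, the recovery of the conformal class requires the two metrics to agree to second order at the boundary, so Theorem \ref{th3} has weaker hypotheses even in the smooth case. On the other hand, the non-trapping assumption of Theorem \ref{th2} is shown in \cite{GMT} to be automatic for smooth metrics. Burago and Ivanov \cite{BI} proved boundary rigidity in a $C^2$ neighborhood of the Euclidean metric. For general simple metrics of low regularity, the results that we know concern the linear problem: Ilmavirta and Kykk\"anen \cite{IK} proved the injectivity of the X-ray transform on Lipschitz functions for simple $C^{1,1}$ metrics, and Kirkkopelto, Manu and Salo \cite{KMS} studied $L^p$ functions in nonsmooth geometries.

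The proofs in \cite{PU,Gu,GMT} use that a normal operator of the X-ray transform is pseudo-differential. For a $C^2$ metric, the kernel of this operator is merely continuous off the diagonal, and we do not use it. Our argument has two parts.

The first part is an identity. Let $h$ be a holomorphic function on $M_1$ and let $\omega$ be a holomorphic $1$-form on $M_2$. Theorem \ref{th5} extends $h$ to a function invariant under the flow of $g_1$, and $\omega$ to a function invariant under the flow of $g_2$, by adding higher modes. On $\pl SM$, the product of these two functions is invariant under the common scattering map. Its total flux therefore vanishes, and this flux is a constant multiple of $\int_{\pl M}h\,\omega$. Classical function theory then gives Theorem \ref{th3}. Invariant functions with one-sided Fourier series, and their products, are familiar from \cite{PSU14,GMT,GLP}. The point here is to multiply functions coming from different metrics, so that no invariant function has to be transported from one surface to the other.

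The second part is Theorem \ref{th5}. The Pestov identity is an estimate in $H^1$, and by duality it only produces solutions in $H^{-1}$. We move it two derivatives down, which is the whole range allowed by a $C^1$ vector field. For this we use Calder\'on's commutator theorem and the microlocal defect measures of G\'erard \cite{Ge} and Tartar \cite{Ta}. See \cite{BDL} for the propagation of such measures with $C^1$ coefficients in the setting of the wave equation. The final recovery of the conformal factor follows Croke \cite{Cr91,Cr05}, together with the covering argument of Zhou \cite{Zh} presented in \cite{GMT}.

The method has limits. It does not reach $C^{1,1}$ metrics, since the continuity of the second derivatives is needed in Lemma \ref{l:comm}. It does not allow trapped geodesics, and it says nothing about Michel's conjecture in higher dimension.

\section{Geometric preliminaries}

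Metrics are of class $C^2$ unless we say that they are smooth. In Sections 2 and 3, $(M,g)$ is non-trapping and has no conjugate points. We view $M$ as a subsurface of a closed connected surface $N$, oriented if $M$ is, and we extend $g$ to $N$. The Gaussian curvature is denoted by $K$.

\subsection{Geodesics}

\begin{lem}\label{l:ext}
The geodesic segments contained in $M$ have bounded length. There is a compact subsurface $M^+$ containing $M$ in its interior such that $(M^+,g')$ is non-trapping and without conjugate points for every $g'$ sufficiently $C^2$-close to $g$.
\end{lem}
\begin{proof}
Longer and longer segments in $M$ would subconverge to a ray. So there is $L$ such that $M$ contains no segment of length $L$. If the second claim fails, there are metrics $g_k\to g$ and neighborhoods $M_k$ shrinking to $M$ such that $(M_k,g_k)$ contains either a segment of length $L$, or a shorter segment with conjugate endpoints. In the latter case the length is bounded below, because the curvatures are bounded. Geodesics and solutions of $\ddot f+Kf=0$ pass to the limit, and we reach a contradiction in $(M,g)$.
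\end{proof}

Let $n$ be the inward unit normal. We denote by $\pl_-SM$, $\pl_0SM$ and $\pl_+SM$ the sets of $(x,v)\in\pl SM$ for which $g(v,n)$ is positive, zero and negative respectively. A \emph{chord} is a geodesic segment that meets $\pl M$ exactly at its two endpoints, transversally. The orbits tangent to the boundary form the image of the $C^1$ map $\R\times\pl_0SM\to SN$, $(t,y)\mapsto\varphi_t(y)$, which has measure zero. Hence almost every vector of $SM$ is tangent to a chord, and almost every $y\in\pl_-SM$ is the initial vector of a chord. Let $\mu$ be the Liouville measure, and let $d\mu_\pl:=|g(v,n)|\,ds\,d\theta$, where $s$ is arclength on $\pl M$ and $\theta$ is the angle in the fiber. The invariance of $\mu$ gives Santal\'o's formula
\begin{equation}\label{santalo}
\int_{SM}f\,d\mu=\int_{\pl_-SM}\int_0^{\tau_g(y)}f(\varphi_t(y))\,dt\,d\mu_\pl(y).
\end{equation}
It also shows that, up to null sets, $\sigma_g:\pl_-SM\to\pl_+SM$ is a bijection preserving $\mu_\pl$.

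We shall use the following result of \cite[Corollary 2]{CW}, see also \cite[Section 6.1]{GMT}: \emph{in a smooth compact Riemannian disk without conjugate points, with arbitrary smooth boundary, every geodesic segment is a shortest curve between its endpoints.}

\begin{lem}\label{l:min}
Every geodesic segment $\gamma$ in $M$ has least length among the curves in $M$ that are homotopic to it with fixed endpoints.
\end{lem}
\begin{proof}
Let $c$ be such a curve, and let $g_k\to g$ be smooth metrics. Let $\gamma_k$ be the $g_k$-geodesic with the same initial vector and parameter interval as $\gamma$. Extend $c$ by a short arc to a curve $c_k$ homotopic to $\gamma_k$. For large $k$, both curves lie in the interior of $M^+$, whose universal cover is a plane. Their lifts have the same endpoints and lie in a smooth compact disk, on which $g_k$ has no conjugate points by Lemma \ref{l:ext}. So $\gamma_k$ is not longer than $c_k$ for $g_k$, and we let $k\to\infty$.
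\end{proof}

\subsection{The Pestov identity}

Assume that $N$ is oriented, and fix a smooth metric $g_0$ on it. The endomorphism $(g_0^{-1}g)^{-1/2}$ is of class $C^2$ and is an orientation preserving isometry from $(TN,g_0)$ to $(TN,g)$. We use it to identify $SN$ with the smooth manifold $\mc N:=S_{g_0}N$. The generator $V$ of the rotations of the fibers is then smooth, while $X$ and $X_\perp:=[X,V]$ are of class $C^1$. We have $\mu=m\mu_0$, where $\mu_0$ is the Liouville measure of $g_0$ and $m\in C^2(N)$ is positive. The structure equations
\begin{equation}\label{struct}
[X,V]=X_\perp,\qquad [V,X_\perp]=X,\qquad [X,X_\perp]=-KV
\end{equation}
hold for smooth metrics \cite{PSU}, and pass to $C^2$ limits.

Let $\Pi_k$ be the projector onto $\ker(V-ik)$. We write $u_k:=\Pi_ku$ and $\Pi_{\geq k}:=\sum_{j\geq k}\Pi_j$. We have $X=\eta_++\eta_-$, where $\eta_\pm:=\frac12(X\pm iX_\perp)$ maps mode $k$ to mode $k\pm1$.

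\begin{lem}\label{l:pestov}
Let $v\in H^1(\mc N)$ have modes $\geq1$, and assume that $V\Pi_{\geq2}Xv\in L^2$.
\begin{itemize}
\item[(i)] We have $\|v\|_{H^1}\leq C\big(\|V\Pi_{\geq2}Xv\|_{L^2}+\|Vv\|_{L^2}\big)$, with $C$ independent of $v$.
\item[(ii)] If $v$ is supported in $SM$ and $\Pi_{\geq2}Xv=0$, then $v=0$.
\end{itemize}
\end{lem}
\begin{proof}
In this proof, norms are those of $L^2(\mu)$. For smooth metrics and functions, the Pestov identity \cite{PSU} reads
\begin{equation}\label{pestov}
\|XVv\|^2-\langle KVv,Vv\rangle=\|VXv\|^2-\|Xv\|^2 .
\end{equation}
It passes to $C^2$ limits of metrics. To extend it to our $v$, take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and put $\chi_j:=\chi(-iV/j)$. The $k$-th mode of $V[X,\chi_j]v$ vanishes for $|k|<cj$, and its norm is at most $C(\|\eta_+v_{k-1}\|+\|\eta_-v_{k+1}\|)$. Since $v\in H^1$, it follows that $VX\chi_jv\to VXv$ in $L^2$. As $XV=VX+X_\perp$, also $XV\chi_jv\to XVv$. On functions with a fixed finite set of modes, $V$ is bounded. Thus $v$ is a limit of smooth functions, with convergence of all the terms in \eqref{pestov}. If $v$ is supported in $SM$, these functions can be taken with support in the interior of $SM^+$.

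Since $Xv$ has modes $\geq0$, the right-hand side of \eqref{pestov} is $\sum_{k\geq0}(k^2-1)\|(Xv)_k\|^2$. Therefore
\begin{equation}\label{pestov2}
\|XVv\|^2-\langle KVv,Vv\rangle+\|(Xv)_0\|^2\leq\|V\Pi_{\geq2}Xv\|^2 .
\end{equation}
So the right-hand side of (i) controls $XVv$ and $(Xv)_0$. It controls $(Xv)_1=\eta_-v_2=\frac1{2i}(XVv)_1$ as well, hence $Xv$, $VXv$ and $X_\perp v=XVv-VXv$. Together with $\|v\|\leq\|Vv\|$, this proves (i).

Since $M^+$ has no conjugate points and its geodesic segments have bounded length, compactness gives $c>0$ such that $\int(|\dot Z|^2-K|Z|^2)\,dt\geq c\int|Z|^2dt$ along every such segment, for every $Z$ vanishing at the endpoints. By \eqref{santalo} on $M^+$ and the approximation above, $\|XVv\|^2-\langle KVv,Vv\rangle\geq c\|Vv\|^2$ when $v$ is supported in $SM$. Now (ii) follows from \eqref{pestov2}.
\end{proof}

\section{Invariant functions for $C^2$ metrics}

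In this section $M$ is oriented, and $\|\cdot\|$ is the norm of $L^2=L^2(\mc N,\mu_0)$. Let $\Delta\geq0$ be the Laplacian of the Sasaki metric of $g_0$. We set $\Lambda:=(1+\Delta)^{1/2}$ and $\|u\|_s:=\|\Lambda^su\|$. The operator $\Lambda$ commutes with $V$, hence with every $\Pi_k$. It is convenient to replace $X$ by
\[
P:=m^{1/2}Xm^{-1/2}=X+q,\qquad q:=-\tfrac12X\log m\in C^1(\mc N),
\]
which is skew-symmetric in $L^2$. It maps $H^2$ to $H^1$ and $H^1$ to $L^2$. By duality, it maps $L^2$ to $H^{-1}$ and $H^{-1}$ to $H^{-2}$. It shifts modes by $\pm1$, and Lemma \ref{l:pestov} remains true with $P$ in place of $X$.

\subsection{Commutators}

Let $\Psi^k$ be the space of classical pseudo-differential operators of order $k$ on $\mc N$. We shall use the commutator theorem of Calder\'on and Coifman--Meyer \cite{Ca,CM}, see also \cite[Sections 3.6 and 4.1]{Tay}: for each $Q\in\Psi^1$,
\begin{equation}\label{calderon}
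\|[Q,c]\|_{L^2\to L^2}\leq C_Q\|c\|_{C^1},\qquad\forall c\in C^1(\mc N).
\end{equation}
Let $\mc A$ be the closure of $\Psi^0$ in the operator norm of $L^2$. It is stable under products and adjoints, and commutators of its elements are compact. The principal symbol extends to a continuous homomorphism from $\mc A$ to $C^0(S^*\mc N)$.

The flow $\varphi_t$ lifts to the continuous flow $\til\varphi_t(y,\zeta):=(\varphi_t(y),d\varphi_t(y)^{-T}\zeta)$ on the cosphere bundle $S^*\mc N$. If $X=X^j\pl_{y_j}$ in coordinates, its generator acts on functions homogeneous of degree $0$ in $\zeta$ by
\begin{equation}\label{H}
H=X^j\pl_{y_j}-(\pl_{y_k}X^j)\,\zeta_j\,\pl_{\zeta_k}.
\end{equation}

\begin{lem}\label{l:comm}
The operator $B:=[P,\Lambda]\Lambda^{-1}$ belongs to $\mc A$. If $A\in\Psi^0$ has principal symbol $a$, then $[P,A]$ belongs to $\mc A$ and has symbol $Ha$.
\end{lem}
\begin{proof}
Write $X=\sum c_jY_j$ with smooth vector fields $Y_j$ and $c_j\in C^1$. We have
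\[
[cY,A]=c[Y,A]+[c,AY]+A\circ(Yc),\qquad [cY,\Lambda]\Lambda^{-1}=c[Y,\Lambda]\Lambda^{-1}+[c,\Lambda]Y\Lambda^{-1},
\]
where $Yc$ acts by multiplication. By \eqref{calderon}, both operators have norm $O(\|c\|_{C^1})$. The same bound holds for the terms coming from $q$. The lemma is standard for smooth coefficients, and we conclude by approximating $c_j$ and $q$ by smooth functions in $C^1$.
\end{proof}

For $\eps\in(0,1]$, we define
\[
T_\eps:=(1+\eps\Lambda)^{-1},\qquad \Lambda_\eps:=\Lambda T_\eps^2,\qquad B_\eps:=T_\eps^2B-(1-T_\eps)^2B^*.
\]
Each $\Lambda_\eps$ is an isomorphism from $H^{-1}$ to $L^2$, and $\Lambda_\eps$ increases to $\Lambda$ as $\eps\to0$. Moreover $\|B_\eps\|\leq2\|B\|$.

\begin{lem}\label{l:reg}
If $u\in H^{-1}$ and $U=\Lambda_\eps u$, then
\begin{equation}\label{PU}
PU=\Lambda_\eps Pu+B_\eps U.
\end{equation}
If $U_n\rightharpoonup0$ weakly in $L^2$ and $\eps_n\in(0,1]$, then $B_{\eps_n}U_n\rightharpoonup0$ and $\|[A,B_{\eps_n}]U_n\|\to0$ for every $A\in\Psi^0$.
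\end{lem}
\begin{proof}
It suffices to check \eqref{PU} for smooth $U$. Since $[P,\Lambda]=B\Lambda$ is symmetric, it also equals $\Lambda B^*$. Moreover $[P,\Lambda^{-1}]=-\Lambda^{-1}B$. From $\Lambda_\eps^{-1}=\Lambda^{-1}+2\eps+\eps^2\Lambda$ we get
\[
Pu=\Lambda_\eps^{-1}PU-\Lambda^{-1}BU+\eps^2\Lambda B^*U.
\]
Applying $\Lambda_\eps$ and using $\eps\Lambda T_\eps=1-T_\eps$ gives \eqref{PU}.

A bounded sequence in $L^2$ is weakly null if and only if it tends to $0$ in $H^{-1}$. Hence the operators $T_{\eps_n}$ preserve weakly null sequences, and so do $B$ and $B^*$. The commutators $[A,B]$ and $[A,B^*]$ are compact. Finally $[A,T_\eps]=T_\eps[\Lambda,A]\,\eps T_\eps$, so that $\|[A,T_\eps]f\|\leq C\|f\|_{-1}$ uniformly in $\eps$. The last claim follows from the Leibniz rule for commutators.
\end{proof}

\subsection{An estimate between $H^{-1}$ and $H^1$}

Let $\mc E$ be the space of $u\in H^{-1}(\mc N)$ that are supported in $SM$, have modes $\geq1$, and satisfy $\Pi_{\geq2}Pu\in H^{-1}$. No condition is imposed on the modes $0$ and $1$ of $Pu$.

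\begin{prop}\label{p:est}
There is $C>0$ such that, for all $u\in\mc E$ and $\eps\in(0,1]$,
\begin{equation}\label{est}
\|\Lambda_\eps u\|\leq C\big(\|\Lambda_\eps\Pi_{\geq2}Pu\|+\|u\|_{-2}\big).
\end{equation}
\end{prop}
\begin{proof}
Otherwise there are $u_n\in\mc E$ and $\eps_n\in(0,1]$ such that $U_n:=\Lambda_{\eps_n}u_n$ and $r_n:=\Lambda_{\eps_n}\Pi_{\geq2}Pu_n$ satisfy
\[
\|U_n\|=1,\qquad\|r_n\|\to0,\qquad\|u_n\|_{-2}\to0.
\]
As $\|U_n\|_{-3}\leq\|u_n\|_{-2}$, we have $U_n\rightharpoonup0$ in $L^2$. Write $B_n:=B_{\eps_n}$. By \eqref{PU},
\begin{equation}\label{eqn}
PU_n=r_n+e_n+B_nU_n,
\end{equation}
where $e_n:=\Lambda_{\eps_n}(\Pi_0+\Pi_1)Pu_n$ satisfies $V(V-i)e_n=0$. Equation \eqref{eqn} shows that $e_n\to0$ in $H^{-2}$.

After extraction, $U_n$ has a defect measure \cite{Ge,Ta}. This is a probability measure $\mm$ on $S^*\mc N$ such that $\langle AU_n,U_n\rangle\to\int a\,d\mm$ for every $A\in\Psi^0$ with principal symbol $a$. By density, the same holds for $A\in\mc A$. We set
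\[
\mc Z:=\{(y,\zeta)\in S^*\mc N\ |\ \zeta(V)=0\}.
\]
We first show that $\mm$ is supported in $\mc Z$, and then use the Pestov identity to rule this out.

\smallskip
\emph{Step 1: the measure $\mm$ is supported over $SM$.} Let $\chi\in C^\infty(\mc N)$ vanish near $SM$. Expanding $\chi\Lambda_{\eps_n}^{-1}U_n=0$ as in the proof of Lemma \ref{l:reg}, we find
\[
\chi U_n=T_{\eps_n}^2[\chi,\Lambda]\Lambda^{-1}U_n-(1-T_{\eps_n})^2\Lambda^{-1}[\chi,\Lambda]U_n .
\]
This tends to $0$ in $L^2$, because $[\chi,\Lambda]\Lambda^{-1}$ and $\Lambda^{-1}[\chi,\Lambda]$ are compact.

\smallskip
\emph{Step 2: for every real $a\in C^\infty(S^*\mc N)$ whose support avoids $\mc Z$,}
\begin{equation}\label{gron}
\Big|\int a\,Ha\,d\mm\Big|\leq2\|B\|\int a^2\,d\mm .
\end{equation}
Choose $A\in\Psi^0$ with principal symbol $a$ and microsupport in $\supp a$. The operator $V(V-i)$ is elliptic there, so $A=QV(V-i)+R$ with $Q\in\Psi^{-2}$ and $R$ smoothing. Hence $Ae_n=Re_n\to0$ in $L^2$. By \eqref{eqn} and Lemma \ref{l:reg},
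\[
P(AU_n)=[P,A]U_n+B_nAU_n+o(1)\quad\text{in }L^2.
\]
By Friedrichs' lemma for $C^1$ coefficients, ${\rm Re}\langle PW,W\rangle=0$ whenever $W$ and $PW$ belong to $L^2$. Taking $W=AU_n$ gives
\[
|{\rm Re}\langle[P,A]U_n,AU_n\rangle|\leq2\|B\|\,\|AU_n\|^2+o(1),
\]
and \eqref{gron} follows from Lemma \ref{l:comm}.

\smallskip
\emph{Step 3: the measure $\mm$ is supported in $\mc Z$.} Let $\xi=(y,\zeta)\notin\mc Z$ with $y\in SM$. The function $f(t):=\zeta\big((\varphi_t^*V)(y)\big)$ vanishes exactly when $\til\varphi_t(\xi)\in\mc Z$. Since $\frac d{dt}\varphi_t^*Y=\varphi_t^*[X,Y]$ for every $C^1$ vector field $Y$, equations \eqref{struct} give $\ddot f+Kf=0$. Consider the maximal compact interval containing $0$ on which $\varphi_t(y)\in SM$. As there are no conjugate points, $f$ has at most one zero in this interval, and $f(0)\neq0$. By moving away from this zero and slightly past the end of the interval, we find $t_*\in\R$ such that $\varphi_{t_*}(y)\notin SM$ and $\til\varphi_t(\xi)\notin\mc Z$ for all $t$ between $0$ and $t_*$.

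The flow $\til\varphi_t$ is only continuous, so we approximate it. Mollifying the coefficients of $X$ at scale $\delta$ gives smooth vector fields $X_\delta$ with
\[
\|X_\delta-X\|_{C^1}=o(1),\qquad\|X_\delta-X\|_{C^0}=O(\delta),\qquad\|X_\delta\|_{C^2}=o(\delta^{-1}).
\]
Let $\til\varphi^\delta_t$ and $H_\delta$ be the associated lifted flow and its generator. Then $\til\varphi^\delta_t\to\til\varphi_t$ uniformly for bounded $t$. Fix a real smooth function $a$ with $a(\xi)=1$ and small support, and put $a_t:=a\circ\til\varphi^\delta_{-t}$. If the support is small enough, then for all small $\delta$ the support of $a_t$ avoids $\mc Z$ for $t$ between $0$ and $t_*$, and the support of $a_{t_*}$ avoids $\supp\mm$.

In coordinates, the variational equations of $X_\delta$ give $\pl_\zeta a_t=O(1)$ and $\pl_ya_t=O(1+\|X_\delta\|_{C^2})=o(\delta^{-1})$. By \eqref{H}, $(H-H_\delta)a_t\to0$ uniformly as $\delta\to0$. Since $\pl_ta_t=-H_\delta a_t$, inequality \eqref{gron} shows that $I(t):=\int a_t^2\,d\mm$ satisfies
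\[
|I'(t)|\leq4\|B\|\,I(t)+o(1),\qquad I(t_*)=0.
\]
By Gronwall's lemma, $I(0)=o(1)$. But $I(0)=\int a^2d\mm$ does not depend on $\delta$, so it vanishes, and $\xi\notin\supp\mm$.

\smallskip
\emph{Step 4: conclusion.} The principal symbol of $A:=V\Lambda^{-1}\in\Psi^0$ vanishes on $\mc Z$. Hence $\|AU_n\|\to0$. The functions $v_n:=\Lambda^{-1}U_n$ have modes $\geq1$ and satisfy $\|v_n\|_1=1$ and $\|Vv_n\|\to0$. We have $Pv_n=\Lambda^{-1}(PU_n-BU_n)$ and $\Pi_{\geq2}e_n=0$, so \eqref{eqn} yields
\[
V\Pi_{\geq2}Pv_n=\Pi_{\geq2}\big(Ar_n+A(B_n-B)U_n\big)=\Pi_{\geq2}(B_n-B)AU_n+o(1)
\]
in $L^2$. Here we used Lemma \ref{l:reg} and the compactness of $[A,B]$. Thus $\|V\Pi_{\geq2}Pv_n\|\to0$, and Lemma \ref{l:pestov}(i) gives $\|v_n\|_1\to0$. This is a contradiction.
\end{proof}

\begin{cor}\label{c:est}
There is $C>0$ such that $\|u\|_{-1}\leq C\|\Pi_{\geq2}Pu\|_{-1}$ for all $u\in\mc E$.
\end{cor}
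\begin{proof}
Suppose that $u_n\in\mc E$ satisfy $\|u_n\|_{-1}=1$ and $\|\Pi_{\geq2}Pu_n\|_{-1}\to0$. After extraction, $u_n\to u$ weakly in $H^{-1}$ and strongly in $H^{-2}$. Then $u\in\mc E$ and $\Pi_{\geq2}Pu=0$, and \eqref{est} with $\eps=1$ shows that $u\neq0$. Applying \eqref{est} to $u$ and letting $\eps\to0$, we get $u\in H^1$. This contradicts Lemma \ref{l:pestov}(ii).
\end{proof}

\subsection{Surjectivity: proof of Theorem \ref{th5}}

Extend $m^{1/2}F$ to a function $F'\in H^1(\mc N)$ with modes $\geq1$. Let $u$ be smooth and supported in the interior of $SM$. Then $\Pi_{\geq1}u\in\mc E$ and $\Pi_{\geq2}Pu=\Pi_{\geq2}P\Pi_{\geq1}u$. By Corollary \ref{c:est},
\[
|\langle u,F'\rangle|=|\langle\Pi_{\geq1}u,F'\rangle|\leq C\|F'\|_1\|\Pi_{\geq2}Pu\|_{-1}.
\]
The Hahn--Banach theorem provides $w'\in H^1(\mc N)$ such that $\langle\Pi_{\geq2}Pu,w'\rangle=-\langle u,F'\rangle$ for all such $u$. This means that $P\Pi_{\geq2}w'=F'$ in the interior of $SM$, and we take $w:=m^{-1/2}\Pi_{\geq2}w'$. \qed

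\medskip
The metric $g$ makes $N$ a Riemann surface, through isothermal coordinates. Holomorphic functions solve $\Delta_gh=0$, an elliptic equation with $C^2$ coefficients, so they belong to $C^2\cap H^3_{\rm loc}$. We view a $1$-form $\omega$ as the function $(x,v)\mapsto\omega_x(v)$ on $SM$.

\begin{cor}\label{c:inv}
Let $h$ be a function and $\omega$ a $1$-form, both holomorphic near $M$. There are $w,\nu\in H^1(SM)$ such that $Xw=X\nu=0$, and such that $w-h$ and $\nu-\omega$ have modes $\geq2$.
\end{cor}
\begin{proof}
Both $h$ and $\omega$ belong to $H^2(SM)$. They have modes $0$ and $1$ respectively, and they are annihilated by $\eta_-$. So $Xh$ and $X\omega$ belong to $H^1(SM)$ and have modes $\geq1$. Apply Theorem \ref{th5} with $F=-Xh$ and with $F=-X\omega$.
\end{proof}

\section{Scattering rigidity}

\subsection{The flux identity}

\begin{prop}\label{p:flux}
Under the assumptions of Theorem \ref{th3}, let $h$ be a holomorphic function near $M_1$ and let $\omega$ be a holomorphic $1$-form near $M_2$. Then the integral of $h\,\omega$ over the common boundary vanishes.
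\end{prop}
\begin{proof}
We write $\pl M$ and $\pl SM$ for the common boundaries, and $\sigma$ for the common scattering map. The measure $\mu_\pl$ is the same for both metrics. Let $w\in H^1(SM_1)$ and $\nu\in H^1(SM_2)$ be the invariant functions that Corollary \ref{c:inv} associates to $h$ and $\omega$. Their traces belong to $L^2(\pl SM)$.

For smooth $f$ on $SM_i$, integration along chords and \eqref{santalo} give
\[
\int_{\pl_-SM}|f\circ\sigma-f|\,d\mu_\pl\leq\int_{SM_i}|Xf|\,d\mu .
\]
As $\sigma$ preserves $\mu_\pl$, this inequality extends to $f\in H^1(SM_i)$ by density. Therefore $w\circ\sigma=w$ and $\nu\circ\sigma=\nu$ almost everywhere on $\pl_-SM$. The integrable function $w\nu$ then has the same $\mu_\pl$-integral over $\pl_-SM$ and over $\pl_+SM$.

Let $T$ be the positive unit tangent of $\pl M$, and write $v=\cos\theta\,T+\sin\theta\,n$. Since the boundary orientations agree, $\theta$ is a positively oriented angle for both surfaces. We have shown that
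\begin{equation}\label{flux}
\int_{\pl M}\int_0^{2\pi}w\,\nu\,\sin\theta\,d\theta\,ds=0.
\end{equation}
On almost every boundary fiber, $w$ and $\nu$ lie in the Hardy space of the circle, with
\[
w=h+\sum_{k\geq2}w_k,\qquad \nu=\omega(T)e^{i\theta}+\sum_{k\geq2}\nu_k .
\]
So $w\nu$ has modes $\geq1$, and its first mode is $h\,\omega(T)e^{i\theta}$. The inner integral in \eqref{flux} is thus equal to $i\pi\,h\,\omega(T)$.
\end{proof}

\subsection{The conformal class: proof of Theorem \ref{th3}}

What remains is function theory, in the spirit of \cite{Ro,Be}. Let $\mc O(M_i)$ be the algebra of functions holomorphic near $M_i$. Let $A(M_i)$ be the algebra of functions continuous on $M_i$ and holomorphic in its interior. We use three classical facts.
\begin{itemize}
\item Every non-compact Riemann surface has a Cauchy kernel $C(\zeta,z)$, which is a $1$-form in $\zeta$ and a function of $z$, holomorphic off the diagonal and with a simple pole of residue $1$ on it \cite{BS}.
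\item $\mc O(M_i)$ is uniformly dense in $A(M_i)$ \cite{Bi}.
\item The characters of $A(M_i)$ are the evaluations at points of $M_i$ \cite{Ar}.
\end{itemize}

Let $h\in\mc O(M_1)$, and take a Cauchy kernel on a non-compact connected neighborhood of $M_2$. By Proposition \ref{p:flux}, the function
\[
\til h(z):=\frac1{2\pi i}\int_{\pl M_2}h(\zeta)\,C(\zeta,z)
\]
vanishes for $z\notin M_2$. In holomorphic coordinates, both $\pl M_2$ and $h|_{\pl M_2}$ are of class $C^2$. By the Plemelj--Privalov jump theorem, $\til h$ is of class $C^1$ up to the boundary of $M_2$, with boundary value $h$. The same holds with the roles of $M_1$ and $M_2$ exchanged.

By density and the maximum principle, $A(M_1)$ and $A(M_2)$ have the same boundary values. This defines an isomorphism of Banach algebras $A(M_2)\to A(M_1)$. Passing to characters, it is of the form $f\mapsto f\circ\psi$ for a homeomorphism $\psi:M_1\to M_2$ which is the identity on the boundary. For $f\in\mc O(M_2)$, the function $f\circ\psi$ is holomorphic in the interior and $C^1$ up to the boundary. Near any given point of $M_2$, some such $f$ is a local coordinate. Hence $\psi$ is holomorphic in the interior and $C^1$ on $M_1$, and the same is true of $\psi^{-1}$. Thus $\psi^*g_2=e^{2\rho}g_1$ with $\rho$ continuous, and $\rho=0$ on $\pl M_1$ because $\psi$ is an isometry along the boundary. \qed

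\section{Lens and boundary rigidity}

\subsection{The conformal factor}

The next lemma combines the arguments of Croke \cite{Cr91} and Zhou \cite{Zh}.

\begin{lem}\label{l:factor}
In the setting of Theorem \ref{th3}, assume that $\tau_{g_1}=\tau_{g_2}$ almost everywhere. Assume also that every loop in $M_2$ of length at most $2\sup\tau_{g_2}$ is contractible. Then $\psi$ is an isometry.
\end{lem}
\begin{proof}
Almost every $y\in\pl_-SM$ is the initial vector of chords $\gamma_1\subset M_1$ and $\gamma_2\subset M_2$ with the same endpoints and the same length $\tau(y)$. Suppose that $\psi\circ\gamma_1$ were shorter than $\gamma_2$. Then the loop formed by these two curves would be contractible, which contradicts Lemma \ref{l:min}. So $\int_{\gamma_1}e^\rho\geq\tau(y)$. By \eqref{santalo},
\[
\int_{M_1}e^\rho\,dA_{g_1}\geq\Area(M_1),\qquad\int_{M_1}e^{2\rho}\,dA_{g_1}=\Area(M_2)=\Area(M_1).
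\]
Therefore $\int_{M_1}(e^\rho-1)^2\,dA_{g_1}\leq0$, and $\rho=0$.
\end{proof}

\subsection{Lens rigidity: proof of Theorem \ref{th4}}

Let $(\tau,\sigma)$ be the common lens data, and let $\varphi^i_t$ be the geodesic flow of $g_i$. Every $y\in SM_1$ can be written as $y=\varphi^1_t(z)$ with $z\in\pl SM$ and $0\leq t\leq\tau(z)$. We set
\[
\Phi(y):=\varphi^2_t(z)=\varphi^2_{t-\tau(z)}(\sigma(z))\in SM_2 .
\]
This does not depend on the choice of $(z,t)$, because $\sigma(z)$ and $\tau(z)-t$ are the exit vector and the exit time of $y$. The set of admissible pairs $(z,t)$ is compact, since $\tau$ is bounded and upper semi-continuous. It follows that $\Phi$ is continuous. Exchanging the two surfaces gives its inverse. So $\Phi:SM_1\to SM_2$ is a homeomorphism which conjugates the flows and is the identity on the boundary.

The kernel of $\pi_1(SM_i)\to\pi_1(M_i)$ is generated by a fiber over a boundary point. Hence $\Phi$ induces an isomorphism between $\pi_1(M_1)$ and $\pi_1(M_2)$, and we identify these groups. They are free, hence residually finite. Only finitely many conjugacy classes contain a loop in $M_2$ of length at most $2\sup\tau$. Choose a normal subgroup of finite index which avoids the non-trivial ones among these classes and lies in the kernels of both orientation characters. Let $\widehat M_1$ and $\widehat M_2$ be the corresponding covers, and let $G$ be their deck group. They are orientable, non-trapping and without conjugate points, and their exit times are at most $\sup\tau$.

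As in \cite{Cr05}, $\Phi$ lifts to a $G$-equivariant conjugacy $\widehat\Phi:S\widehat M_1\to S\widehat M_2$. On the boundary it covers the identity, so it comes from an equivariant isometry $\pl\widehat M_1\to\pl\widehat M_2$. Through this isometry the two covers have the same lens data.

Orient $\widehat M_1$. Its positively oriented fibers are freely homotopic to each other, while a fiber of the trivial circle bundle $S\widehat M_2$ is not freely homotopic to its inverse. We can therefore orient $\widehat M_2$ so that $\widehat\Phi$ preserves the orientation of every boundary fiber. The two covers then have the same oriented boundary.

Theorem \ref{th3} and Lemma \ref{l:factor} give an isometry $\widehat\psi:\widehat M_1\to\widehat M_2$ extending the identification of the boundaries. For $\alpha\in G$, the maps $\alpha^{-1}\widehat\psi\alpha$ and $\widehat\psi$ are holomorphic and agree on the boundary, so they coincide. Hence $\widehat\psi$ descends to the required isometry $M_1\to M_2$. \qed

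\subsection{From boundary distance to lens data}

If $\beta_{g_1}=\beta_{g_2}$, the two boundaries have the same arclength, because the ratio of $\beta_{g_i}$ to the distance along the boundary tends to $1$ near the diagonal. So the identification of $\pl SM_1$ with $\pl SM_2$ makes sense. The following is a variant of the argument in \cite[Section 6.2]{GMT}. It concerns chords only, and in exchange it assumes nothing about the second surface.

\begin{lem}\label{l:chord}
Let $(M_1,g_1)$ be a non-trapping disk without conjugate points, and let $(M_2,g_2)$ be a compact connected surface with the same boundary and the same boundary distance $\beta$. For every chord of $M_1$, there is a chord of $M_2$ with the same initial vector, final vector and length, and it is a shortest curve.
\end{lem}
\begin{proof}
Let $\gamma$ be a chord of $M_1$ from $(x,v)$ to $(x',v')$, of length $\ell$. Parametrize the boundary near $x=x_0$ by arclength $s\mapsto x_s$, with velocity $T$ at $s=0$. As $x$ and $x'$ are not conjugate, $\gamma$ belongs to a $C^1$ family of chords joining $x_s$ to $x'$. They are shortest curves by Lemma \ref{l:min}. The first variation formula gives
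\[
\beta(x_s,x')=\ell-cs+o(s),\qquad c:=g_1(v,T)\in(-1,1).
\]

Let $i\in\{1,2\}$, and let $\zeta$ be any unit speed shortest curve from $x$ to $x'$ in $M_i$. Choose coordinates centered at $x$ in which $M_i$ is a half-plane, and let $|\cdot|$ be the norm given by $g_i$ at $x$. Let $e$ be a limit point of $\zeta(t)/t$ as $t\to0$, so that $|e|\leq1$. The function $d_{g_i}(\cdot,x')$ is $1$-Lipschitz. It equals $\ell-t$ at $\zeta(t)$, and $\ell-c\lambda t+o(t)$ at $x_{\lambda t}$. Therefore
\[
|1-c\lambda|\leq|e-\lambda T|,\qquad\forall\lambda\in\R .
\]
Taking $\lambda=0$ and then $\lambda$ small, we find $|e|=1$ and $g_i(e,T)=c$. As $e$ lies in the half-plane, $e=v$. So $\zeta$ leaves the boundary transversally, and it is the geodesic with initial vector $v$ until it meets the boundary again. By symmetry, its final vector is $v'$.

For $i=1$, this shows that $\gamma$ is the only shortest curve from $x$ to $x'$. Hence $\beta(x,x'')+\beta(x'',x')>\beta(x,x')$ for every boundary point $x''\notin\{x,x'\}$. For $i=2$, this inequality shows that $\zeta$ meets the boundary only at its endpoints. So $\zeta$ is the required chord.
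\end{proof}

\subsection{Boundary rigidity: proof of Theorems \ref{th1} and \ref{th2}}

\begin{proof}[Proof of Theorem \ref{th2}]
Almost every incoming vector starts a chord of $g_1$. By Lemma \ref{l:chord}, the two metrics have the same lens data almost everywhere. We conclude with Theorem \ref{th3} and Lemma \ref{l:factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We check that Theorem \ref{th4} applies. By strict convexity, every $y\in\pl_-SM$ starts a chord of $M_1$, and $\tau_{g_1}(y)\to0$ as $y$ approaches $\pl_0SM$. By Lemma \ref{l:chord}, the same is true in $M_2$, and the lens data agree on $\pl_-SM$.

Consider the set of unit vectors over the interior of $M_2$ that are tangent to a chord. It is non-empty, and it is open by transversality. It is relatively closed, because chords whose initial vectors approach $\pl_0SM$ have length tending to $0$. By connectedness, every geodesic segment of $M_2$ that meets the interior is part of a chord.

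Next, no geodesic segment of $g_2$ lies in $\pl M_2$. Otherwise $\beta$ would equal the boundary arclength on short subarcs of it, and this contradicts the strict convexity of $\pl M_1$. Consequently $M_2$ is non-trapping, $\tau_{g_2}=0$ on $\pl_0SM$, and the lens data agree everywhere.

The chords of $M_2$ are shortest curves, so none of their interior points is conjugate to the initial point. The two endpoints of a chord are conjugate exactly when the exit point has zero derivative with respect to the initial angle. This condition only involves the scattering map, and it fails for $g_1$. By Sturm's separation theorem, $M_2$ has no conjugate points. Theorem \ref{th4} now gives $\psi$.
\end{proof}

Uniqueness in $C^2$ yields a stability statement under a priori bounds of the same order. It applies, for instance, to $C^2$-closed sets of simple metrics that are uniformly positive definite and bounded in $C^{2,\alpha}$, for any $\alpha>0$.

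\begin{cor}
Let $\mc K$ be a $C^2$-compact set of non-trapping metrics without conjugate points on the disk $M$. For every $\eps>0$ there is $\delta>0$ with the following property. If $g_1,g_2\in\mc K$ and $\sup|\beta_{g_1}-\beta_{g_2}|<\delta$, then $(1-\eps)g_1\leq\psi^*g_2\leq(1+\eps)g_1$ for some $C^1$ diffeomorphism $\psi$ fixing $\pl M$ pointwise.
\end{cor}
\begin{proof}
A sequence of counterexamples with $\delta\to0$ has a subsequence converging to a pair of metrics in $\mc K$ with the same boundary distance. The isometry given by Theorem \ref{th2} for this pair satisfies the required inequalities for all late terms of the subsequence, which is a contradiction.
\end{proof}

\begin{thebibliography}{PSU14}

\bibitem[Ar]{Ar} R. Arens, \emph{The closed maximal ideals of algebras of functions holomorphic on a Riemann surface}, Rend. Circ. Mat. Palermo \textbf{7} (1958), 245--260.

\bibitem[BS]{BS} H. Behnke and K. Stein, \emph{Entwicklung analytischer Funktionen auf Riemannschen Fl\"achen}, Math. Ann. \textbf{120} (1949), 430--461.

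\bibitem[Be]{Be} M. I. Belishev, \emph{The Calder\'on problem for two-dimensional manifolds by the BC-method}, SIAM J. Math. Anal. \textbf{35} (2003), 172--182.

\bibitem[Bi]{Bi} E. Bishop, \emph{Subalgebras of functions on a Riemann surface}, Pacific J. Math. \textbf{8} (1958), 29--50.

\bibitem[BI]{BI} D. Burago and S. Ivanov, \emph{Boundary rigidity and filling volume minimality of metrics close to a flat one}, Ann. of Math. \textbf{171} (2010), 1183--1211.

\bibitem[BDL]{BDL} N. Burq, B. Dehman and J. Le Rousseau, \emph{Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold}, Anal. PDE \textbf{17} (2024).

\bibitem[Ca]{Ca} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem[CM]{CM} R. Coifman and Y. Meyer, \emph{Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires}, Ann. Inst. Fourier \textbf{28} (1978), 177--202.

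\bibitem[Cr90]{Cr90} C. B. Croke, \emph{Rigidity for surfaces of nonpositive curvature}, Comment. Math. Helv. \textbf{65} (1990), 150--169.

\bibitem[Cr91]{Cr91} C. B. Croke, \emph{Rigidity and the distance between boundary points}, J. Differential Geom. \textbf{33} (1991), 445--464.

\bibitem[Cr05]{Cr05} C. B. Croke, \emph{Boundary and lens rigidity of finite quotients}, Proc. Amer. Math. Soc. \textbf{133} (2005), 3663--3668.

\bibitem[CW]{CW} C. B. Croke and H. Wen, \emph{Scattering data versus lens data on surfaces}, arXiv:1508.03081.

\bibitem[Ge]{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

\bibitem[Gu]{Gu} C. Guillarmou, \emph{Lens rigidity for manifolds with hyperbolic trapped sets}, J. Amer. Math. Soc. \textbf{30} (2017), 561--599.

\bibitem[GLP]{GLP} C. Guillarmou, T. Lefeuvre and G. P. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. \textbf{174} (2025).

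\bibitem[GMT]{GMT} C. Guillarmou, M. Mazzucchelli and L. Tzou, \emph{Boundary and lens rigidity for non-convex manifolds}, Amer. J. Math. \textbf{143} (2021), 533--575. Section numbers refer to the November 2017 version of arXiv:1711.10059.

\bibitem[IK]{IK} J. Ilmavirta and A. Kykk\"anen, \emph{Pestov identities and X-ray tomography on manifolds of low regularity}, Inverse Probl. Imaging \textbf{17} (2023).

\bibitem[KMS]{KMS} P. Kirkkopelto, M. Manu and M. Salo, \emph{Regularity for the geodesic X-ray transform in nonsmooth geometry}, arXiv:2606.14221.

\bibitem[Mi]{Mi} R. Michel, \emph{Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}, Invent. Math. \textbf{65} (1981), 71--83.

\bibitem[Mu]{Mu} R. G. Mukhometov, \emph{On a problem of reconstructing Riemannian metrics}, Sibirsk. Mat. Zh. \textbf{22} (1981), 119--135.

\bibitem[Ot]{Ot} J.-P. Otal, \emph{Sur les longueurs des g\'eod\'esiques d'une m\'etrique \`a courbure n\'egative dans le disque}, Comment. Math. Helv. \textbf{65} (1990), 334--347.

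\bibitem[PSU14]{PSU14} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom. \textbf{98} (2014), 147--181.

\bibitem[PSU23]{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Geometric Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University Press, 2023.

\bibitem[PU]{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. \textbf{161} (2005), 1093--1110.

\bibitem[Ro]{Ro} H. L. Royden, \emph{The boundary values of analytic and harmonic functions}, Math. Z. \textbf{78} (1962), 1--24.

\bibitem[Tar]{Ta} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 193--230.

\bibitem[Tay]{Tay} M. E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.

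\bibitem[Zh]{Zh} X. Zhou, Ph.D. thesis, 2011.

\end{thebibliography}

\end{document}
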